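\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\newtheorem{Prop}{Proposition}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Id}{\mathrm{Id}}

\title{Local rigidity of the trivial Hamiltonian action of non-uniform lattices in Hofer's metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider smooth Hamiltonian actions of irreducible non-uniform lattices of higher rank on closed positively monotone symplectic manifolds of any dimension. We prove that the trivial action is isolated in Hofer's metric and in the spectral metric. On $\mathbb{C}P^n$, it is also isolated in the $C^0$-topology. For subgroups of finite index in $SL(m,\mathbb{Z})$, $m\ge 3$, the image of every Hamiltonian action is finite or uniformly discrete, with an explicit constant. We do not decide whether actions with infinite image exist.
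\end{abstract}

\section{Introduction}
In \cite{P}, Polterovich used distortion to obstruct Hamiltonian actions of lattices. An element $u$ of a finitely generated group is called distorted if
\begin{equation*}
    \lim_{k\rightarrow\infty}\frac{|u^k|}{k}=0,
\end{equation*}
where $|\cdot|$ is the word length. In particular, we count elements of finite order as distorted. In this paper, a \emph{non-uniform higher-rank lattice} is an irreducible non-cocompact lattice in a connected semisimple Lie group with finite center, no compact factors and real rank at least two. The basic examples are the subgroups of finite index in $SL(m,\mathbb{Z})$, $m\ge 3$.

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and let $\Ham(M,\omega)$ be its group of Hamiltonian diffeomorphisms. Polterovich showed that every homomorphism from such a lattice to $\Ham(M,\omega)$ is trivial if $\pi_2(M)=0$ and the universal cover satisfies a filling condition. Franks--Handel studied distortion on all closed oriented surfaces, including the sphere (\cite{FH}). The theorems of Brown--Fisher--Hurtado apply when the dimension is small compared with the rank (\cite{BFH}), and Rodriguez Hertz--Wang recently studied real-analytic actions with an ergodic volume (\cite{RHW}). These works leave open the case of smooth actions on $\mathbb{C}P^n$ for large $n$.

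The local form of the problem asks whether an action close to the trivial one must be trivial. For actions which are close together with their derivatives, this is the subject of the stability theorem of Stowe (\cite{St}) and the rigidity theorem of Fisher--Margulis (\cite{FM}). We answer the question for Hofer's metric, which gives no control of derivatives. Throughout the paper, $(M,\omega)$ is monotone in the sense that
\begin{equation*}
    [\omega]=\lambda\cdot c_1\in H^2(M;\mathbb{R})
\end{equation*}
for a constant $\lambda>0$. This class contains every Fano manifold with an anticanonical K\"ahler form.

We denote by $\gamma$ the spectral norm on $\Ham(M,\omega)$ with coefficients in $\mathbb{F}_2$ (see Section 3). It is bounded above by Hofer's norm. So Theorem 1 below remains true when $\gamma$ is replaced by Hofer's norm.

\begin{Thm}[local rigidity and discreteness]
Let $(M,\omega)$ be a closed monotone symplectic manifold.
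\begin{enumerate}
    \item Let $\Gamma$ be a non-uniform higher-rank lattice with a finite generating set $\Sigma$. There is $\epsilon>0$, depending only on $\Gamma$ and $\Sigma$, such that every homomorphism $\rho:\Gamma\rightarrow\Ham(M,\omega)$ with
    \begin{equation*}
        \gamma(\rho(s))<\epsilon\lambda \ \ \ (\forall s\in\Sigma)
    \end{equation*}
    is trivial.
    \item Let $\Gamma$ be a subgroup of finite index in $SL(m,\mathbb{Z})$, $m\ge3$, and let $\rho:\Gamma\rightarrow\Ham(M,\omega)$ be a homomorphism. Then $\rho(\Gamma)$ is finite, or
    \begin{equation*}
        \gamma(\phi)\ge\frac{\lambda}{24} \ \ \ (\forall \phi\in\rho(\Gamma)\setminus\{\Id\}).
    \end{equation*}
\end{enumerate}
\end{Thm}

Shelukhin proved that $\gamma$ is $C^0$-continuous on $\Ham(\mathbb{C}P^n)$ (\cite{Sh}). So Theorem 1 has the following consequence.

\begin{Cor}
For every non-uniform higher-rank lattice $\Gamma$, the trivial homomorphism $\Gamma\rightarrow\Ham(\mathbb{C}P^n)$ is isolated in the $C^0$-topology. Moreover, there is a $C^0$-neighborhood $\mathcal{U}$ of the identity, depending only on $n$, such that $\rho(\Gamma)\cap\mathcal{U}=\{\Id\}$ for every $\Gamma$ as in Theorem 1 (2) and every $\rho:\Gamma\rightarrow\Ham(\mathbb{C}P^n)$ with infinite image.
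\end{Cor}

\begin{Rem}
Theorem 1 settles only the local problem. We do not prove that all Hamiltonian actions of these lattices have finite image. The discreteness in (2) fails for cocompact lattices, because some cocompact lattices of higher rank have dense images in groups $PU(n+1)\subset\Ham(\mathbb{C}P^n)$.
\end{Rem}

We deduce Theorem 1 from a statement about a single map. We call $\phi\in\Ham(M,\omega)$ distorted if it is distorted in some finitely generated subgroup of $\Ham(M,\omega)$.

\begin{Thm}[doubling of the spectral norm]
Let $(M,\omega)$ be a closed monotone symplectic manifold and let $\phi\in\Ham(M,\omega)$ be distorted.
\begin{enumerate}
    \item If $2\gamma(\phi)+\gamma(\phi^2)<\lambda/2$, then $\gamma(\phi^2)=2\gamma(\phi)$.
    \item If $\phi\neq\Id$, then $\sup_{k\ge1}\gamma(\phi^k)\ge\lambda/6$.
\end{enumerate}
\end{Thm}

No assumption is made on the periodic points of $\phi$. The closest earlier results are the lower bounds of Atallah--Shelukhin for the spectral norm of maps of finite order (\cite{AS}).

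The idea of the proof is that distortion forces the action of every capped periodic orbit to be $\lambda/2$ times its mean index. Then the Floer complex has no generator of degree $n+1$ with small action. If the spectral norm failed to double, such a generator would have to exist.

\section{Distortion elements and non-uniform lattices}
We write $[g,w]=gwg^{-1}w^{-1}$. For a conjugation invariant norm such as $\gamma$, the triangle inequality gives
\begin{equation}\label{comm}
    \gamma([g,w])\le 2\gamma(g)
\end{equation}
for all $g$ and $w$. In this section, we find distorted elements whose powers are all commutators with one fixed element.

We use three theorems on a non-uniform higher-rank lattice $\Gamma\subset G$. Let $Z$ be the intersection of $\Gamma$ with the center of $G$, and put $\overline{\Gamma}=\Gamma/Z$.
\begin{itemize}
    \item (Arithmeticity, \cite{M}.) There is a $\mathbb{Q}$-simple, $\mathbb{Q}$-isotropic adjoint group $\mathbf{G}$ such that $\mathbf{G}(\mathbb{R})^0$ is the adjoint group of $G$ and $\overline{\Gamma}$ is commensurable with $\mathbf{G}(\mathbb{Z})$.
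    \item (Normal subgroup theorem, \cite{M}.) Every infinite normal subgroup of $\Gamma$ has finite index.
    \item (Lubotzky--Mozes--Raghunathan, \cite{LMR}.) Every unipotent element $u\in\overline{\Gamma}$ satisfies $|u^k|=O(\log k)$. Since $Z$ is finite, its lifts to $\Gamma$ are distorted as well.
\end{itemize}

\begin{Lem}
Every non-uniform higher-rank lattice $\Gamma$ contains elements $g,w$ such that $u=[g,w]$ is distorted, has infinite order, and satisfies $u^k=[g,w^k]$ for all $k$.
\end{Lem}

The identity $u^k=[g,w^k]$ holds as soon as $w$ commutes with $gwg^{-1}$. We first find such a pair in $\overline{\Gamma}$ for which $[g,w]$ is a non-trivial unipotent element. Let $\mathbf{S}$ be a maximal $\mathbb{Q}$-split torus of $\mathbf{G}$, and let $\mathbf{U}$ be the unipotent radical of a minimal parabolic $\mathbb{Q}$-subgroup containing $\mathbf{S}$. The group $N=\overline{\Gamma}\cap\mathbf{U}(\mathbb{R})$ is nilpotent and Zariski dense in $\mathbf{U}$.

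If $N$ is not abelian, we take a non-central element $w$ of the second center of $N$, and $g\in N$ which does not commute with $w$. Then $[g,w]$ is central in $N$, so this pair works.

Assume that $N$ is abelian. Then $\mathbf{U}$ is abelian. The root spaces of two adjacent simple $\mathbb{Q}$-roots do not commute, so $\dim\mathbf{S}=1$. The centralizer of $\mathbf{S}$ is an almost direct product $\mathbf{S}\mathbf{L}$, where $\mathbf{L}$ is reductive and $\mathbb{Q}$-anisotropic. Since $G$ has real rank at least two, $\mathbf{L}(\mathbb{R})$ is not compact. Its subgroup $\mathbf{L}(\mathbb{Z})$ is cocompact by the Godement criterion, hence infinite. So there is $g\neq1$ in $\overline{\Gamma}\cap\mathbf{L}(\mathbb{Z})$, and $g$ normalizes $N$.

If $g$ centralized $N$, it would act trivially on the Lie algebra of $\mathbf{U}$ and, by duality, on that of the opposite unipotent subgroup. These two subalgebras generate the Lie algebra of $\mathbf{G}$, which would give $g=1$. So some $w\in N$ does not commute with $g$, and this pair works.

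Finally, we lift $g$ and $w$ to $\Gamma$. Then $w$ and $gwg^{-1}$ commute modulo the finite central subgroup $Z$, and they commute after we replace $w$ by $w^{|Z|}$. The image of $[g,w]$ in $\overline{\Gamma}$ is still a non-trivial unipotent element. This proves Lemma 1.

\begin{Lem}
Let $\Gamma$ be a subgroup of finite index in $SL(m,\mathbb{Z})$, $m\ge3$, and let $g\in\Gamma$ be a non-scalar matrix. Then there are $t,w\in\Gamma$ and a non-trivial unipotent $u\in\Gamma$ such that
\begin{equation*}
    u^k=[[g,t],w^k] \ \ \ (\forall k\in\mathbb{Z}).
\end{equation*}
\end{Lem}

The group $\Gamma$ contains a non-trivial power of each elementary matrix, and only scalars commute with all of these powers. So there is a transvection $t\in\Gamma$ with $h=[g,t]\neq1$. As $h$ is a product of two transvections, $h-1$ has rank one or two.

There is a non-zero integer vector $v$ such that $hv=v$ and the image of $h-1$ is not contained in $\mathbb{Q}v$. Indeed, in rank two any non-zero fixed vector works, and one exists because $m\ge3$. In rank one the fixed space has dimension $m-1\ge2$, and we take $v$ outside the image of $h-1$.

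Hence there is an integer covector $f$ with $f(v)=0$ and $f\circ h^{-1}\neq f$. After multiplying $f$ by a positive integer, $w=1+v\otimes f$ lies in $\Gamma$. Both $f$ and $f\circ h^{-1}$ vanish on $v$, so
\begin{equation*}
    [h,w^k]=1+k\, v\otimes(f\circ h^{-1}-f).
\end{equation*}
Thus $u=[h,w]$ has the required properties. This proves Lemma 2.

\section{Floer homology and spectral norm}
For $H\in C^{\infty}(S^1\times M)$, let $\phi_H^t$ be the flow of the vector field given by $\omega(X_{H_t},\cdot)=-dH_t$, and put $\phi_H=\phi_H^1$. The functions
\begin{equation*}
    H^{(k)}(t,x)=kH(kt,x), \ \ \ H^-(t,x)=-H(-t,x)
\end{equation*}
generate $\phi_H^k$ and $\phi_H^{-1}$. We identify $1$-periodic orbits of $H^{(k)}$ with $k$-periodic orbits of $H$. We call $H$ non-degenerate if $1$ is not an eigenvalue of $d\phi_H$ at any fixed point.

A capped orbit $\bar{x}$ is a contractible $1$-periodic orbit $x$ together with a spanning disc $v$, where discs of equal area are identified. Its $k$-th iterate is denoted by $\bar{x}^{(k)}$. It has an action
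\begin{equation*}
    A_H(\bar{x})=-\int_{D^2}v^*\omega+\int_0^1H(t,x(t))dt
\end{equation*}
and a mean index $\Delta_H(\bar{x})\in\mathbb{R}$. If it is non-degenerate, it also has a Conley--Zehnder index $\mu_{CZ}(\bar{x})$. Our normalization gives index $n$ to a maximum of a $C^2$-small Morse function. For example, the origin has mean index $2\theta$ for the function $-\pi\theta|z|^2$ on $\mathbb{C}$, which generates a clockwise rotation.

The mean index depends continuously on the linearized flow and is homogeneous under iteration. In the non-degenerate case,
\begin{equation}\label{gap}
    |\mu_{CZ}(\bar{x})-\Delta_H(\bar{x})|\le n
\end{equation}
holds (\cite{SZ}). We also need the iteration formula (\cite{SZ,L}). Assume that $x$ and $x^{(2)}$ are non-degenerate. Then there are $r\le n$ and $\theta_1,\dots,\theta_r\in(0,1)$ such that
\begin{equation}\label{iter}
    \mu_{CZ}(\bar{x}^{(k)})=k\Delta_H(\bar{x})+\sum_{j=1}^r\big(1-2\{k\theta_j\}\big) \ \ \ (k=1,2).
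\end{equation}
Here $\{\cdot\}$ is the fractional part, and $e^{\pm2\pi i\theta_j}$ are the eigenvalues of $d\phi_H$ at $x(0)$ which lie on the unit circle.

\begin{Lem}
Assume that $x$ and $x^{(2)}$ are non-degenerate. If $\mu_{CZ}(\bar{x})=n$ and $\Delta_H(\bar{x})<1$, then $\mu_{CZ}(\bar{x}^{(2)})=n$.
\end{Lem}

Formula (\ref{iter}) with $k=1$ gives $\Delta_H(\bar{x})=(n-r)+2\sum_j\theta_j$. This is less than $1$, so $r=n$ and every $\theta_j$ is less than $1/2$. Then the same formula with $k=2$ gives
\begin{equation*}
    \mu_{CZ}(\bar{x}^{(2)})=4\sum_{j=1}^n\theta_j+\sum_{j=1}^n(1-4\theta_j)=n.
\end{equation*}
This proves Lemma 3.

Attaching a sphere $B$ to the capping changes $A_H$ by $-\omega(B)$ and $\Delta_H$ by $-2c_1(B)$. So the augmented action of Ginzburg--G\"urel (\cite{GG}),
\begin{equation*}
    \widetilde{A}_H(x)=A_H(\bar{x})-\frac{\lambda}{2}\Delta_H(\bar{x}),
\end{equation*}
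does not depend on the capping. Reversal of time identifies the orbits of $H$ with those of $H^-$, and it changes the signs of $A$, $\Delta$ and $\widetilde{A}$.

For non-degenerate $H$, let $(CF_*(H),d)$ be the Floer complex over $\mathbb{F}_2$. It is generated by the capped orbits and graded by $\mu_{CZ}$. By monotonicity, it is finite dimensional in each degree. For a non-zero homogeneous chain $z$, let $l(z)$ be the largest action of a generator appearing in $z$. The fundamental class $[M]$ corresponds to a non-zero class in $HF_n(H)$, and its spectral invariant is
\begin{equation*}
    c(H)=\min\{l(z) \ | \ z\in CF_n(H), \ dz=0, \ z \textrm{ represents } [M]\}.
\end{equation*}
The following properties are standard (\cite{Sc,Oh}). The function $c$ is continuous in the uniform norm of $H$, so it extends to degenerate Hamiltonians. The number $c(H)$ is always the action of a capped orbit of $H$. The sum
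\begin{equation*}
    \gamma(H)=c(H)+c(H^-)
\end{equation*}
defines a conjugation invariant pseudo-norm on the universal cover of $\Ham(M,\omega)$. The spectral norm
\begin{equation*}
    \gamma(\phi)=\inf\{\gamma(H) \ | \ \phi_H=\phi\}
\end{equation*}
is a conjugation invariant norm, bounded above by Hofer's norm. In particular, $\gamma(\phi)>0$ for $\phi\neq\Id$.

\begin{Lem}
If $\gamma(H)<\lambda/2$, then $\gamma(\phi_H)=\gamma(H)$.
\end{Lem}

Assume that $\phi_K=\phi_H$ and $\gamma(K)<\gamma(H)$. The two isotopies differ by a Hamiltonian loop, generated by some function $F$. The triangle inequality gives
\begin{equation*}
    0<\gamma(H)-\gamma(K)\le\gamma(F)\le\gamma(H)+\gamma(K)<\lambda.
\end{equation*}
The orbits of $F$ form a connected family of critical points of the action functional. So the actions of the capped orbits of $F$ lie in one coset $a+\lambda\mathbb{Z}$, and those of $F^-$ lie in $-a+\lambda\mathbb{Z}$. Hence $\gamma(F)\in\lambda\mathbb{Z}$, a contradiction. This proves Lemma 4.

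We need two more results from the literature. The first is the bound of Kislev--Shelukhin on Usher's boundary depth (\cite{U}).

\begin{Lem}[\cite{KS}]
Let $H$ be non-degenerate, let $b\in CF_j(H)$ be a non-zero boundary, and let $\delta>0$. Then there is $e\in CF_{j+1}(H)$ such that
\begin{equation*}
    de=b, \ \ \ l(e)\le l(b)+\gamma(\phi_H)+\delta.
\end{equation*}
\end{Lem}

The second describes the leading term of the pair-of-pants product.

\begin{Lem}[\cite{Se,CGG}]
Assume that $H$ and $H^{(2)}$ are non-degenerate. The pair-of-pants product, which corresponds to the quantum product in homology, is given by a chain map
\begin{equation*}
    *:CF_i(H)\otimes CF_j(H)\longrightarrow CF_{i+j-n}(H^{(2)})
\end{equation*}
with the following properties.
\begin{enumerate}
    \item If $\bar{z}$ appears in $\bar{x}*\bar{y}$, then $A_{H^{(2)}}(\bar{z})\le A_H(\bar{x})+A_H(\bar{y})$. Equality is possible only if $x=y$ and $z=x^{(2)}$.
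    \item If $\mu_{CZ}(\bar{x}^{(2)})=2\mu_{CZ}(\bar{x})-n$, then $\bar{x}^{(2)}$ appears in $\bar{x}*\bar{x}$ with coefficient $1$.
\end{enumerate}
\end{Lem}

In this product, the pair of pants is a branched double cover of the cylinder. The solutions of energy zero are the covers of trivial cylinders, and such a solution is regular when its index is zero. By monotonicity, the possible action differences form a discrete set. So the two properties survive the small perturbations needed for transversality.

\section{Proof of the main theorems}
We begin with the effect of distortion on periodic orbits.

\begin{Prop}
Let $\phi_H$ be distorted. After adding a constant to $H$, we have
\begin{equation*}
    \widetilde{A}_{H^{(k)}}(x)=0
\end{equation*}
for every $k\ge1$ and every contractible $k$-periodic orbit $x$ of $H$.
\end{Prop}

\begin{Rem}
The use of action differences against distortion is due to Polterovich (\cite{P}), and its formulation by a cocycle is due to Gal--K\k{e}dra (\cite{GK}). The cocycle below is of the kind used by Py on monotone manifolds (\cite{Py}). The growth of action differences under iteration is compared with that of mean index differences in \cite{GG} and, on negatively monotone manifolds, by Sugimoto (\cite{Su}).
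\end{Rem}

Let $\pi:\mathcal{L}\rightarrow M$ be the bundle of Lagrangian subspaces of $TM$. It is compact and connected. We fix a compatible almost complex structure, and let $p:P\rightarrow M$ be the unit circle bundle of $(\Lambda^n_{\mathbb{C}}TM)^{\otimes2}$, regarded as a principal $\mathbb{R}/\mathbb{Z}$-bundle. Its real Chern class is $2c_1=\frac{2}{\lambda}[\omega]$. So it has a connection form $\alpha$ with $d\alpha=-\frac{2}{\lambda}p^*\omega$. There is a bundle map
\begin{equation*}
    {\det}^2:\mathcal{L}\longrightarrow P, \ \ \ L\mapsto(e_1\wedge\dots\wedge e_n)^{\otimes2},
\end{equation*}
where $e_1,\dots,e_n$ is any orthonormal basis of $L$. We put
\begin{equation*}
    \eta=-\frac{\lambda}{2}({\det}^2)^*\alpha\in\Omega^1(\mathcal{L}),
\end{equation*}
so that $d\eta=\pi^*\omega$.

A symplectomorphism $\psi$ induces a diffeomorphism $\widehat{\psi}$ of $\mathcal{L}$. Let $\widehat{X}_t$ be the vector field generating $\widehat{\phi}_H^t$, and define
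\begin{equation*}
    S_k(L)=\int_0^k\big(H_t\circ\pi-\eta(\widehat{X}_t)\big)(\widehat{\phi}_H^t(L))\,dt.
\end{equation*}
By Cartan's formula,
\begin{equation*}
    dS_k=\eta-(\widehat{\phi}_H^k)^*\eta.
\end{equation*}
This calculation applies to any Hamiltonian. So $\eta-\widehat{\psi}^*\eta$ is exact for every $\psi\in\Ham(M,\omega)$. Let $\ell(\psi)$ be the difference between the maximum and the minimum of a primitive. This number depends only on $\psi$. The identity
\begin{equation*}
    \eta-(\widehat{\psi}_1\widehat{\psi}_2)^*\eta=(\eta-\widehat{\psi}_2^*\eta)+\widehat{\psi}_2^*(\eta-\widehat{\psi}_1^*\eta)
\end{equation*}
gives $\ell(\psi_1\psi_2)\le\ell(\psi_1)+\ell(\psi_2)$. Hence, on a finitely generated subgroup, $\ell$ is bounded by a multiple of the word length. Since $\phi_H$ is distorted,
\begin{equation}\label{slow}
    \frac{\max S_k-\min S_k}{k}=\frac{\ell(\phi_H^k)}{k}\longrightarrow0 \ \ \ (k\rightarrow\infty).
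\end{equation}

Let $\bar{x}$ be a $k$-periodic orbit with a capping $v$, and let $L$ be a Lagrangian subspace at $x(0)$. A unitary trivialization of $v^*TM$ trivializes $v^*P$. In this trivialization $\alpha=d\vartheta+a$, where $\vartheta\in\mathbb{R}/\mathbb{Z}$ is the fiber coordinate and $a$ is a $1$-form on the disc with $da=-\frac{2}{\lambda}v^*\omega$. Let $\vartheta(t)\in\mathbb{R}$ be a continuous lift of the coordinate of ${\det}^2(\widehat{\phi}_H^t(L))$. By Stokes' theorem,
\begin{equation*}
    S_{kj}(L)=jA_{H^{(k)}}(\bar{x})+\frac{\lambda}{2}\big(\vartheta(kj)-\vartheta(0)\big) \ \ \ (j\ge1).
\end{equation*}
The mean index is the asymptotic rotation number of ${\det}^2$ along the orbit of any Lagrangian subspace (\cite{BG}). With our sign convention, this means
\begin{equation*}
    \Delta_{H^{(k)}}(\bar{x})=-\lim_{j\rightarrow\infty}\frac{\vartheta(kj)-\vartheta(0)}{j}.
\end{equation*}
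Therefore
\begin{equation*}
    \lim_{j\rightarrow\infty}\frac{S_{kj}(L)}{kj}=\frac{1}{k}\widetilde{A}_{H^{(k)}}(x).
\end{equation*}
Fix a contractible $1$-periodic orbit $y$ of $H$, which exists by Floer theory. Applying the last formula to $x$ and $y$ and using (\ref{slow}), we obtain $\widetilde{A}_{H^{(k)}}(x)=k\widetilde{A}_H(y)$. It remains to subtract the constant $\widetilde{A}_H(y)$ from $H$. This proves Proposition 1.

\begin{Prop}
Assume that the augmented actions of all contractible $1$-periodic orbits of $H$ and of $H^{(2)}$ vanish. Then $c(H)\ge0$. If in addition
\begin{equation*}
    2c(H)+\gamma(\phi_H^2)<\frac{\lambda}{2},
\end{equation*}
then $c(H^{(2)})=2c(H)$.
\end{Prop}

We choose $H_i\rightarrow H$ in the $C^{\infty}$-topology so that $H_i$ and $H_i^{(2)}$ are non-degenerate. Let $\delta_i$ be the largest absolute value of the augmented action of a contractible $1$-periodic orbit of $H_i$ or $H_i^{(2)}$. Any sequence of such orbits with $i\rightarrow\infty$ has a subsequence converging to a contractible orbit of $H$ or $H^{(2)}$. A capping of the limit induces cappings of the nearby orbits, for which the actions and the mean indices converge. Since the augmented action is independent of the capping, $\delta_i\rightarrow0$.

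By (\ref{gap}), every generator $\bar{x}$ of $CF_*(H_i)$ or $CF_*(H_i^{(2)})$ satisfies
\begin{equation}\label{lower}
    A(\bar{x})\ge\frac{\lambda}{2}\Delta(\bar{x})-\delta_i\ge\frac{\lambda}{2}\big(\mu_{CZ}(\bar{x})-n\big)-\delta_i.
\end{equation}
In degree $n$, this gives $c(H_i)\ge-\delta_i$. Hence $c(H)\ge0$.

Now assume the additional inequality. By continuity, there is $\delta>0$ such that
\begin{equation}\label{room}
    2c(H_i)+\gamma(\phi_{H_i}^2)+\delta<\frac{\lambda}{2}-\delta_i, \ \ \ c(H_i)+\delta_i<\frac{\lambda}{2}
\end{equation}
for all large $i$. We fix such an $i$. Let $z\in CF_n(H_i)$ be a cycle representing $[M]$ with $l(z)=c(H_i)$, and let $\bar{x}_1,\dots,\bar{x}_s$ be the generators in $z$ whose action is $c(H_i)$. The underlying orbits $x_1,\dots,x_s$ are distinct, because a capping of an orbit is determined by its action.

By (\ref{lower}) and (\ref{room}), each $\bar{x}_j$ has mean index less than $1$. So Lemma 3 gives
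\begin{equation*}
    \mu_{CZ}(\bar{x}_j^{(2)})=n=2\mu_{CZ}(\bar{x}_j)-n.
\end{equation*}
Then Lemma 6 implies
\begin{equation*}
    z*z=\bar{x}_1^{(2)}+\dots+\bar{x}_s^{(2)}+(\textrm{terms of action less than } 2c(H_i)).
\end{equation*}
The class $[M]$ is the unit of the quantum product. So $z*z$ is a cycle which represents $[M]$, and $l(z*z)=2c(H_i)$. In particular, $c(H_i^{(2)})\le2c(H_i)$.

Suppose that this inequality is strict. Let $z'\in CF_n(H_i^{(2)})$ be a cycle representing $[M]$ with $l(z')<2c(H_i)$. Then $b=z*z-z'$ is a non-zero boundary with $l(b)=2c(H_i)$. By Lemma 5 and (\ref{room}), there is a non-zero chain $e\in CF_{n+1}(H_i^{(2)})$ with
\begin{equation*}
    l(e)\le2c(H_i)+\gamma(\phi_{H_i}^2)+\delta<\frac{\lambda}{2}-\delta_i.
\end{equation*}
But (\ref{lower}) says that every generator of degree $n+1$ has action at least $\lambda/2-\delta_i$. This contradiction shows that $c(H_i^{(2)})=2c(H_i)$ for all large $i$. Passing to the limit proves Proposition 2.

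Next, we prove Theorem 2. Let $\phi$ be distorted and assume that $2\gamma(\phi)+\gamma(\phi^2)<\lambda/2$. We choose $H$ generating $\phi$ with
\begin{equation*}
    2\gamma(H)+\gamma(\phi^2)<\frac{\lambda}{2}.
\end{equation*}
Adding a constant to $H$ does not change $\gamma(H)$, so we may normalize $H$ as in Proposition 1. Then the augmented actions for $H^-$ and $(H^-)^{(2)}=(H^{(2)})^-$ vanish too.

By Proposition 2, both $c(H)$ and $c(H^-)$ are non-negative. Hence each of them is at most $\gamma(H)$. Since $\gamma(\phi^{-2})=\gamma(\phi^2)$, the second part of Proposition 2 applies to both $H$ and $H^-$. We obtain
\begin{equation*}
    \gamma(H^{(2)})=2c(H)+2c(H^-)=2\gamma(H)<\frac{\lambda}{2}.
\end{equation*}
Lemma 4, applied to $H$ and $H^{(2)}$, gives $\gamma(\phi^2)=2\gamma(\phi)$. This is Theorem 2 (1).

For (2), assume that $\sup_k\gamma(\phi^k)<\lambda/6$. Every power of $\phi$ is distorted and satisfies the assumption of (1). So $\gamma(\phi^{2^j})=2^j\gamma(\phi)$ for all $j$. The left hand side is bounded, hence $\gamma(\phi)=0$ and $\phi=\Id$. This proves Theorem 2.

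Now we prove Theorem 1 (1). Let $g,w,u\in\Gamma$ be as in Lemma 1, and let $|g|$ be the word length of $g$ with respect to $\Sigma$. By the normal subgroup theorem, the quotient $Q$ of $\Gamma$ by the normal closure of $u$ is finite. Let $D$ be the diameter of $Q$ with respect to $\Sigma$. We put
\begin{equation*}
    \epsilon=\frac{1}{\max\{12|g|,6D\}},
\end{equation*}
which does not depend on $(M,\omega)$. Assume that $\gamma(\rho(s))<\epsilon\lambda$ for all $s\in\Sigma$. By (\ref{comm}),
\begin{equation*}
    \sup_k\gamma(\rho(u)^k)=\sup_k\gamma([\rho(g),\rho(w)^k])\le2\gamma(\rho(g))<2|g|\epsilon\lambda\le\frac{\lambda}{6}.
\end{equation*}
The element $\rho(u)$ is distorted in $\rho(\Gamma)$, so Theorem 2 (2) gives $\rho(u)=\Id$. Thus $\rho$ factors through $Q$. Every element of the finite group $\rho(\Gamma)$ is then a product of at most $D$ generators and their inverses, so its spectral norm is less than $\lambda/6$. Elements of finite order are distorted. A second application of Theorem 2 (2) shows that $\rho$ is trivial.

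Finally, we prove Theorem 1 (2). Assume that $\rho(g)\neq\Id$ and $\gamma(\rho(g))<\lambda/24$ for some $g\in\Gamma$. If $g$ were scalar, $\rho(g)$ would have order two, and Theorem 2 (2) would give $\gamma(\rho(g))\ge\lambda/6$. So $g$ is not scalar. Let $t,w,u$ be as in Lemma 2. Using (\ref{comm}) twice, we obtain
\begin{equation*}
    \sup_k\gamma(\rho(u)^k)\le2\gamma(\rho([g,t]))\le4\gamma(\rho(g))<\frac{\lambda}{6}.
\end{equation*}
The element $u$ is unipotent, hence distorted, and Theorem 2 (2) gives $\rho(u)=\Id$. As $u$ has infinite order, the kernel of $\rho$ is infinite. By the normal subgroup theorem, $\rho(\Gamma)$ is finite. This proves Theorem 1.

\begin{thebibliography}{99}
\bibitem{AS} M. S. Atallah, E. Shelukhin, Hamiltonian no-torsion, Geom. Topol. 27 (2023).
\bibitem{BG} J. Barge, \'E. Ghys, Cocycles d'Euler et de Maslov, Math. Ann. 294 (1992).
\bibitem{BFH} A. Brown, D. Fisher, S. Hurtado, Zimmer's conjecture for actions of $SL(m,\mathbb{Z})$, Invent. Math. 221 (2020); Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles, arXiv:2105.14541.
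\bibitem{CGG} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel, Pseudo-rotations and holomorphic curves, Selecta Math. 26 (2020).
\bibitem{FM} D. Fisher, G. Margulis, Almost isometric actions, property (T), and local rigidity, Invent. Math. 162 (2005).
\bibitem{FH} J. Franks, M. Handel, Distortion elements in group actions on surfaces, Duke Math. J. 131 (2006).
\bibitem{GK} \'S. Gal, J. K\k{e}dra, A cocycle on the group of symplectic diffeomorphisms, Adv. Geom. 11 (2011).
\bibitem{GG} V. L. Ginzburg, B. Z. G\"urel, Action and index spectra and periodic orbits in Hamiltonian dynamics, Geom. Topol. 13 (2009).
\bibitem{KS} A. Kislev, E. Shelukhin, Bounds on spectral norms and barcodes, Geom. Topol. 25 (2021).
\bibitem{L} Y. Long, Index Theory for Symplectic Paths with Applications, Birkh\"auser, 2002.
\bibitem{LMR} A. Lubotzky, S. Mozes, M. S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, Publ. Math. IH\'ES 91 (2000).
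\bibitem{M} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.
\bibitem{Oh} Y.-G. Oh, Spectral invariants, analysis of the Floer moduli space, and geometry of the Hamiltonian diffeomorphism group, Duke Math. J. 130 (2005).
\bibitem{P} L. Polterovich, Growth of maps, distortion in groups and symplectic geometry, Invent. Math. 150 (2002).
\bibitem{Py} P. Py, Quasi-morphismes et invariant de Calabi, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).
\bibitem{RHW} F. Rodriguez Hertz, Z. Wang, Real-analytic actions of higher-rank lattices preserving an ergodic volume, arXiv:2611.27557.
\bibitem{SZ} D. Salamon, E. Zehnder, Morse theory for periodic solutions of Hamiltonian systems and the Maslov index, Comm. Pure Appl. Math. 45 (1992).
\bibitem{Sc} M. Schwarz, On the action spectrum for closed symplectically aspherical manifolds, Pacific J. Math. 193 (2000).
\bibitem{Se} P. Seidel, The equivariant pair-of-pants product in fixed point Floer cohomology, Geom. Funct. Anal. 25 (2015).
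\bibitem{Sh} E. Shelukhin, Viterbo conjecture for Zoll symmetric spaces, Invent. Math. 230 (2022).
\bibitem{St} D. Stowe, The stationary set of a group action, Proc. Amer. Math. Soc. 79 (1980).
\bibitem{Su} Y. Sugimoto, No $C^1$-recurrence of iterations of symplectomorphisms, arXiv preprint, 2023.
\bibitem{U} M. Usher, Hofer's metrics and boundary depth, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\end{thebibliography}

\end{document}
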